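\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vc}[1]{\mathbf{#1}}
\newcommand{\vcg}[1]{\boldsymbol{#1}}
\newcommand{\mt}[1]{\mathsf{#1}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On the energy of austenite--martensite interfaces\\ in nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
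\maketitle

\begin{abstract}
The Kohn--M\"uller law predicts the energy of an interface between austenite and twinned martensite, and explains why twins branch. It is known to hold in scalar, geometrically linear and two-dimensional models. We prove it in three-dimensional, frame-indifferent elasticity for a generic pair of twin-related variants. If $\eps$ is the energy per unit area of a twin boundary and $\beta$ is the relative stiffness of austenite, then every configuration has energy at least $c\min\{\eps^{2/3},(\beta\eps)^{1/2},\beta\}$. No boundary condition is imposed, and the phase boundary is free among uniformly Lipschitz graphs. We also show that, as the twins become fine, this order is reached at the habit planes of the crystallographic theory and at no other interface. The proof uses a quantitative form of the plane strain theorem to carry information from the phase boundary into the martensite along characteristic lines.
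\end{abstract}

\section{Introduction}

In most shape memory alloys a single variant of martensite cannot meet austenite without stress. The reason is the Hadamard jump condition: two constant deformation gradients can be joined across a plane of normal $\vc m$ only if their difference has the form $\vc b\otimes\vc m$. The crystal therefore alternates thin layers of two variants, with gradients $\mt G_1,\mt G_2$, and meets the jump condition on average:
\begin{equation}\label{CTM}
\mt G_2-\mt G_1=\vc c\otimes\vcg\nu,\qquad (1-\lambda)\mt G_1+\lambda\mt G_2=\mt 1+\vc b\otimes\vc m,\qquad \lambda\in(0,1).
\end{equation}
These are the equations of the crystallographic theory of martensite, which Ball and James \cite{BJ87} obtained from minimising sequences of a nonlinear elastic energy. They leave two questions open. They do not fix the size of the twins or the energy of the interface. They also take the simple layering for granted, although more complicated mixtures of the same two variants lead to a continuum of further, nonclassical, interfaces \cite{BC}.

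Kohn and M\"uller \cite{KM92,KM94} answered the first question in a scalar model. For a specimen of unit size, with surface energy $\eps$ and relative stiffness $\beta$ of the austenite, the minimal energy is of order
\begin{equation}\label{law}
\Phi(\eps,\beta):=\min\bigl\{\eps^{2/3},\ (\beta\eps)^{1/2},\ \beta\bigr\}.
\end{equation}
The three terms correspond to branched twins, straight twins and a single variant; see also \cite{Conti00,Conti06}.

Scaling laws of this kind have since been proved in geometrically linear elasticity. We mention \cite{CDMZ} in two dimensions, the work of Capella and Otto \cite{CO09,CO12} on the cubic to tetragonal transformation, and the recent results of Conti and Misiats \cite{CM} on two variants in general domains. With full frame indifference, Chan and Conti \cite{CC} obtained matching bounds in two dimensions, under affine Dirichlet conditions. In three-dimensional nonlinear elasticity, which is the setting of \eqref{CTM}, branched microstructures were constructed by Seiner, Plucinsky, Dabade, Bene\v sov\'a and James \cite{SPDBJ}. To our knowledge the corresponding lower bound has remained open.

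The lower bound does not follow by perturbation from the linear theory. The nonlinear two well problem has many irregular stress-free solutions \cite{MS}, which have no linear counterpart. Moreover, the martensite is held by the austenite on one side only, so one cannot argue with material fibres stretched between two clamped ends.

Our starting point is an argument of Della Porta \cite[Thm.~3.1]{DP} for junctions between martensitic plates. By the plane strain theorem \cite{BJ91}, a stress-free mixture of two variants maps all lines in a certain direction $\vc p$ to parallel lines, with constant elongation. Affine data on a surface transversal to $\vc p$ are thus transported into the body, where they force the deformation to be affine. We show that this mechanism survives a small elastic energy, down to the length scale of the twins. If the elastic energy in the martensite is of order $h^2$, oscillations on scales much larger than $h$ cannot appear along a characteristic line unless they are present where the line leaves the austenite. The twins must then be fine far from the interface as well, and this costs surface energy.

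Section \ref{Model} introduces the energy and the known results we use. In Section \ref{Rigid} we prove a quantitative plane strain theorem for maps that need not be injective. Section \ref{Prop} contains the propagation argument, and Section \ref{Lam} brings in the surface energy. The main results are in Section \ref{Main}. Theorem \ref{ThmLaw} establishes the law \eqref{law}. Theorem \ref{ThmSel} shows that only the solutions of \eqref{CTM} reach it, which answers the second question above. Theorem \ref{ThmDir} treats affine Dirichlet data on arbitrary Lipschitz domains. The limits of these results are discussed in Section \ref{Concl}.

\section{A model for the austenite--martensite interface}\label{Model}

The energy well of austenite is $SO(3)$. The two variants are given by distinct symmetric positive definite matrices $\mt U_1,\mt U_2$ with the same determinant $d$, and we put $K:=SO(3)\mt U_1\cup SO(3)\mt U_2$. We assume that they form a twin, that is, $\mt R\mt U_2=\mt U_1+\vc a\otimes\vc n$ for some $\mt R\in SO(3)$ and $\vc a,\vc n\in\R^3$.

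Choose $\vc p$ orthogonal to $\vc n$ and to $\mt U_1\vc a$, normalised by $|\mt U_1\vc p|=1$, and set $\vc w:=\mt U_1^2\vc p$. Then $\mt U_2^2\vc p=\vc w$ and $\vc p\cdot\vc w=1$. Hence
\[
K\subset\PP:=\{\mt F\in\R^{3\times3}:\ \mt F^T\mt F\vc p=\vc w,\ \det\mt F=d\},
\]
and every $\mt F\in\PP$ satisfies
\begin{equation}\label{Pid}
|\mt F\vc p|=1,\qquad (\cof\mt F)\vc w=d\,\mt F\vc p .
\end{equation}
For any matrix we have $\mt F\vc p\cdot(\cof\mt F)\vc w=\det\mt F$. The equality case in the Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{Ppc}
\PP=\{\mt F:\ |\mt F\vc p|\le1,\ |(\cof\mt F)\vc w|\le d,\ \det\mt F=d\}.
\end{equation}
By the weak continuity of minors, if uniformly Lipschitz maps $\vc y_j$ converge uniformly to $\vc y$ and $\dist(\nabla\vc y_j,\PP)\to0$ in $L^2_{loc}$, then $\nabla\vc y\in\PP$ a.e. In particular $K^{qc}\subset\PP$.

For the interface problem we make the nondegeneracy assumption
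\begin{equation}\label{H}\tag{H}
|\vc p|\ne1,\qquad |\vc w|\neq1,\qquad\text{neither $\mt U_1$ nor $\mt U_2$ has middle eigenvalue $1$.}
\end{equation}
The last condition implies that no matrix $\mt Q+\vc b\otimes\vc m$ with $\mt Q\in SO(3)$ lies in $K$. Indeed, otherwise the quadratic form of some $\mt U_i^2-\mt 1$ would vanish on $\vc m^\perp$, and so could not be definite on any plane.

Let $\Omega:=(-1,1)^3$ and fix $L\ge0$. The orientation of the lattice relative to $\Omega$ is arbitrary. We denote by $\mathcal G_L$ the set of $L$-Lipschitz functions $f\colon[-1,1]^2\to[-\frac12,\frac12]$. Each $f\in\mathcal G_L$ defines an austenite region, a martensite region and a phase boundary:
\[
A=\Omega\cap\{x_3<f(x_1,x_2)\},\quad M=\Omega\cap\{x_3>f(x_1,x_2)\},\quad \Gamma=\Omega\cap\{x_3=f(x_1,x_2)\}.
\]
A \emph{configuration} is a triple $(f,\vc y,\chi)$ with $f\in\mathcal G_L$, $\vc y\in W^{1,2}(\Omega;\R^3)$ and $\chi\in BV(M;\{1,2\})$. Its energy is
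\begin{equation}\label{energy}
I_{\eps,\beta}(f,\vc y,\chi):=\beta E_A+E_M+\eps|D\chi|(M),
\end{equation}
where
\[
E_A:=\int_A\dist^2(\nabla\vc y,SO(3))\dd\vc x,\qquad E_M:=\int_M\dist^2(\nabla\vc y,SO(3)\mt U_{\chi(\vc x)})\dd\vc x .
\]
In \cite{KM94} the phase boundary is a fixed plane. Here it is an unknown, and it may for instance zigzag on the scale of the twins.

\begin{definition}
A matrix is a \emph{simple laminate} if it lies on a segment $[\mt G_1,\mt G_2]$ with $\mt G_i\in SO(3)\mt U_i$ and $\mt G_2-\mt G_1$ of rank one. A plane of unit normal $\vc m$ is a \emph{classical habit plane} if \eqref{CTM} has a solution with $\mt G_i\in SO(3)\mt U_i$.
\end{definition}

We write $B(\vc x,r)$ for open balls and $B_r:=B(\vc0,r)$. Constants may depend on $\mt U_1,\mt U_2$ and $L$. We shall use the following published results.
\begin{itemize}
\item[(R1)] \emph{Geometric rigidity} \cite[Thm.~3.1]{FJM}. For every ball $B$ and $\vc y\in W^{1,2}(B;\R^3)$ there is $\mt Q\in SO(3)$ with $\|\nabla\vc y-\mt Q\|_{L^2(B)}\le C\|\dist(\nabla\vc y,SO(3))\|_{L^2(B)}$, where $C$ is independent of $B$. The same holds for the wells $SO(3)\mt U_i$.
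\item[(R2)] \emph{Truncation} \cite[Prop.~A.1]{FJM}. Let $\omega$ be a ball or a box, and let $\vc u\in W^{1,2}(\omega;\R^3)$ satisfy $|\nabla\vc u|\le k+\varphi$, with $k>0$ constant. There is a $Ck$-Lipschitz map $\tilde{\vc u}$ with $\|\nabla\vc u-\nabla\tilde{\vc u}\|_{L^2}\le C\|\varphi\|_{L^2}$. The constant depends only on the shape of $\omega$.
\item[(R3)] \emph{Finite surface energy} \cite{DM}. Let $\vc y$ be Lipschitz in a ball $B$, with $\nabla\vc y\in K$ a.e., and suppose that $\{\nabla\vc y\in SO(3)\mt U_1\}$ has finite perimeter. Then the boundary of this set consists of pieces of planes which extend to $\partial B$ and do not meet in $B$.
\item[(R4)] \emph{Branch sets} \cite{Rickman,Vaisala}. Let $\vc y$ be a Lipschitz map on a domain $\omega\subset\R^3$, with $\det\nabla\vc y=d>0$ a.e. It is quasiregular, and so it is locally bi-Lipschitz outside a relatively closed null set of topological dimension at most one. The complement of this set in $\omega$ is connected.
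\end{itemize}

When $\beta$ is small, $E_A$ can be much larger than $E_M$. We therefore need a truncation that moves no energy from $A$ to $M$.

\begin{lemma}\label{LemTrunc}
There are $N,C$ such that for every configuration there is an $N$-Lipschitz map $\tilde{\vc y}\colon\Omega\to\R^3$ with
\[
\int_M|\nabla\tilde{\vc y}-\nabla\vc y|^2\dd\vc x\le CE_M,\qquad \int_A|\nabla\tilde{\vc y}-\nabla\vc y|^2\dd\vc x\le C(E_A+E_M).
\]
\end{lemma}

\begin{proof}
A change of variables that is piecewise affine in $x_3$ maps $\Omega$ onto itself and $\Gamma$ onto $\{x_3=0\}$. Its bi-Lipschitz constant depends only on $L$. In the new variables $|\nabla\vc y|\le C+\varphi$, with $\int_M\varphi^2\le CE_M$ and $\int_A\varphi^2\le CE_A$.

Let $\vc y^+$ be the truncation of $\vc y|_M$ given by (R2). Write $\bar{\vc x}=(x_1,x_2,-x_3)$ and apply (R2) in $\Omega$ to $\vc u(\vc x):=\vc y(\vc x)-\vc y(\bar{\vc x})$. Since $\vc u$ is odd in $x_3$, replacing its truncation $\tilde{\vc u}$ by the odd part does not increase the error. Then $\tilde{\vc u}=\vc0$ on $\Gamma$. The map equal to $\vc y^+(\vc x)$ in $M$ and to $\vc y^+(\bar{\vc x})+\tilde{\vc u}(\vc x)$ in $A$ has the required properties.
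\end{proof}

Below $\PP_N$ is the set of matrices in $\PP$ of operator norm at most $N$. We always take $N$ so large that $K\subset\PP_N$.

\section{A quantitative rigidity result for plane strains}\label{Rigid}

We first recall the plane strain theorem of Ball and James \cite{BJ91}. We include the short proof, because we do not assume injectivity and because it guides the quantitative version. We write $\partial_{\vc p}\vc y=(\nabla\vc y)\vc p$.

\begin{lemma}\label{LemPS}
Let $\omega\subset\R^3$ be a domain, and let $\vc y$ be Lipschitz with $\nabla\vc y\in\PP$ a.e.\ in $\omega$. Then $\partial_{\vc p}\vc y$ is a constant unit vector $\vc q$, and $\vc q\cdot\vc y(\vc x)-\vc w\cdot\vc x$ is constant.
\end{lemma}

\begin{proof}
Consider an open set on which $\vc y$ is bi-Lipschitz, and put $H:=\vc w\cdot\vc y^{-1}$ on its image. By \eqref{Pid} we have $(\nabla H)\circ\vc y=\partial_{\vc p}\vc y$. Hence $|\nabla H|=1$, and for every test function $\psi$
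\[
\int\nabla H\cdot\nabla\psi\dd\vc z=d\int\partial_{\vc p}(\psi\circ\vc y)\dd\vc x=0 .
\]
So $H$ is harmonic and $2|\nabla^2H|^2=\Delta|\nabla H|^2=0$. By (R4), $\partial_{\vc p}\vc y$ equals a constant $\vc q$ a.e.\ in $\omega$. Finally $\nabla(\vc q\cdot\vc y)=(\nabla\vc y)^T(\nabla\vc y)\vc p=\vc w$.
\end{proof}

For a map of elastic energy $E$, the next theorem splits $\partial_{\vc p}\vc y$ into two parts. One may oscillate on any scale, but has size $E^{1/2}$. The other may vary by the larger amount $E^{1/4}$, but is Lipschitz. The exponent $1/2$ is what produces $\eps^{2/3}$. Subtracting a harmonic function and then using the identity for $\Delta|\nabla H|^2$ is the strategy of \cite{FJM}. We apply it in the deformed configuration, where we replace the inverse of $\vc y$ by a signed sum over preimages.

\begin{theorem}\label{ThmPS}
For every $N$ there are $\kappa,\theta\in(0,1)$ and $C>0$ with the following property. Let $\vc y\colon B_1\to\R^3$ be $N$-Lipschitz, and suppose that $|\vc y(\vc x)-\mt F\vc x-\vc y_0|\le\kappa$ in $B_1$ for some $\mt F\in\PP_N$, $\vc y_0\in\R^3$. Let $E:=\int_{B_1}\dist^2(\nabla\vc y,\PP_N)\dd\vc x$. Then there is $\vc g\colon B_\theta\to\R^3$ such that
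\[
\|\partial_{\vc p}\vc y-\vc g\|_{L^2(B_\theta)}\le CE^{1/2},\qquad \operatorname{Lip}\vc g\le CE^{1/4}.
\]
\end{theorem}

\begin{proof}
We may assume $\vc y_0=\vc 0$. Fix $s\in(0,1)$ with $|\mt G\vc x|\ge4s|\vc x|$ for all $\mt G\in\PP_N$. Take $\kappa=s/2$ and $\theta\in(0,1)$ with $N\theta<s/2$. Then $\vc y(B_\theta)\subset B_s$ and $|\vc y|\ge3s$ on $\partial B_1$. By homotopy with $\mt F\vc x$, the degree of $\vc y$ is $1$ on $D:=B_{2s}$. Consequently
\begin{equation}\label{deg}
\sum_{\vc y(\vc x)=\vc z}\sign\det\nabla\vc y(\vc x)=1\qquad\text{for a.e. }\vc z\in D .
\end{equation}
The function $\delta:=\dist(\nabla\vc y,\PP_N)$ is bounded, so $E\le C$. By \eqref{Pid},
\begin{equation}\label{err}
|(\cof\nabla\vc y)\vc w-d\,\partial_{\vc p}\vc y|+|\det\nabla\vc y-d|+\bigl||\partial_{\vc p}\vc y|-1\bigr|\le C\delta .
\end{equation}

\emph{Step 1: injectivity outside a small set.} Let $Z$ be the set where $\vc y$ is not differentiable or $\det\nabla\vc y<d/2$. Then $|Z|\le CE$ and $|\vc y(Z)|\le CE$. Choose a Borel set $T\subset D$ with $|T|\le CE$ that contains $\vc y(Z)\cap D$ and the points where \eqref{deg} fails. Each $\vc z\in D\setminus T$ has exactly one preimage $\vc x(\vc z)$, and this lies outside $Z$. The area formula and \eqref{deg} give $\int_{\vc y^{-1}(T)}\det\nabla\vc y\dd\vc x=|T|$. Hence $\frac d2|\vc y^{-1}(T)\setminus Z|\le|T|+C|Z|$, and so
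\begin{equation}\label{small}
|T|+|\vc y^{-1}(T)|\le CE .
\end{equation}

\emph{Step 2: an almost harmonic function.} For $\vc z\in D$ set
\[
H(\vc z):=\sum_{\vc y(\vc x)=\vc z}(\vc w\cdot\vc x)\sign\det\nabla\vc y(\vc x).
\]
By the area formula $\|H\|_{L^1(D)}\le C$. If $\vcg\psi\in C_c^\infty(D;\R^3)$, then $\vcg\psi\circ\vc y$ has compact support in $B_1$. The Piola identity gives
\[
\int_DH\dv\vcg\psi\dd\vc z=\int_{B_1}(\vc w\cdot\vc x)(\dv\vcg\psi)(\vc y)\det\nabla\vc y\dd\vc x=-\int_{B_1}\vcg\psi(\vc y)\cdot(\cof\nabla\vc y)\vc w\dd\vc x .
\]
Thus the distributional gradient of $H$ is the push-forward under $\vc y$ of the measure $(\cof\nabla\vc y)\vc w\dd\vc x$. On $D\setminus T$ it has the bounded density
\begin{equation}\label{Y}
\vc Y(\vc z)=\frac{(\cof\nabla\vc y)\vc w}{\det\nabla\vc y}(\vc x(\vc z)),\qquad |\vc Y(\vc z)-\partial_{\vc p}\vc y(\vc x(\vc z))|\le C\delta(\vc x(\vc z)).
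\end{equation}
The push-forward of $\partial_{\vc p}\vc y\dd\vc x$ is divergence free in $D$, since $\int\partial_{\vc p}(\psi\circ\vc y)\dd\vc x=0$ for $\psi\in C^\infty_c(D)$. Therefore $\Delta H=\dv\vcg\rho$ in $D$, where $\vcg\rho$ is the push-forward of $\bigl((\cof\nabla\vc y)\vc w-d\,\partial_{\vc p}\vc y\bigr)\dd\vc x$.

Let $\vcg\rho_1$ and $\vcg\rho_2$ be the restrictions of $\vcg\rho$ to $D\setminus T$ and to $T$. By Step 1 and \eqref{err}, the first is a function and
\[
\|\vcg\rho_1\|_{L^2}^2\le CE,\qquad |\vcg\rho_2|(\R^3)\le CE .
\]
Let $\mathcal N$ be the fundamental solution of the Laplacian, and put $H_i:=\dv(\mathcal N*\vcg\rho_i)$ for $i=1,2$. Then $H_0:=H-H_1-H_2$ is harmonic in $D$ and $\|H_0\|_{L^1(D)}\le C$. In particular $|\nabla H_0|\le C$ in $B_{3s/2}$.

\emph{Step 3: the remainder.} We have $\|\nabla H_1\|^2_{L^2}\le CE$. The distributional gradient of $H_2=H-H_0-H_1$ is a locally finite measure in $D$. Let $\vc r$ be the density of its absolutely continuous part. The weak $(1,1)$ Calder\'on--Zygmund inequality applies to mollifications of $\vcg\rho_2$, and the mollified gradients of $H_2$ converge to $\vc r$ a.e.\ in $D$. By Fatou's lemma, $|\{|\vc r|>t\}|\le CE/t$ for all $t>0$. Hence
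\[
\int_D\min\{|\vc r|,1\}^2\dd\vc z=\int_0^12t\,|\{|\vc r|>t\}|\dd t\le CE .
\]
Now $\vc Y-\nabla H_0=\nabla H_1+\vc r$ a.e.\ in $B_{3s/2}\setminus T$, and the left-hand side is bounded there. It follows that
\begin{equation}\label{YH}
\int_{B_{3s/2}\setminus T}|\vc Y-\nabla H_0|^2\dd\vc z\le CE .
\end{equation}

\emph{Step 4: the harmonic part.} From \eqref{err}--\eqref{YH} we obtain $\int_{B_{3s/2}}\bigl||\nabla H_0|^2-1\bigr|\dd\vc z\le CE^{1/2}$. Testing the identity $2|\nabla^2H_0|^2=\Delta(|\nabla H_0|^2-1)$ with a cut-off function gives $\int_{B_{5s/4}}|\nabla^2H_0|^2\dd\vc z\le CE^{1/2}$. Since $\nabla^2H_0$ is harmonic, $|\nabla^2H_0|\le CE^{1/4}$ in $B_s$.

The map $\vc g:=(\nabla H_0)\circ\vc y$ therefore satisfies the Lipschitz bound. The $L^2$ bound follows from \eqref{Y} and \eqref{YH} on $B_\theta\setminus\vc y^{-1}(T)$, and from \eqref{small} on the rest of $B_\theta$.
\end{proof}

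We shall use the theorem after scaling. Say that an $N$-Lipschitz map $\vc y$ is \emph{almost affine} in $B(\vc x,R)$ if it lies there within $\kappa R$ of an affine map with gradient in $\PP_N$. In that case put $\vc v:=\partial_{\vc p}\vc y$ and $\bar E:=R^{-3}\int_{B(\vc x,R)}\dist^2(\nabla\vc y,\PP_N)$. Let $\bar{\vc v}$ be the mean of $\vc v$ over $B(\vc x,\theta R)$. Then
\begin{align}
R^{-3}\int_{B(\vc x,\theta R)}|\vc v-\bar{\vc v}|&\le C\bar E^{1/4},\label{osc}\\
\int_{B(\vc x,\theta R/2)}|\vc v(\cdot+\vcg\zeta)-\vc v|&\le CR^3\bar E^{1/2}+CR^2|\vcg\zeta|\bar E^{1/4}\qquad\text{for }|\vcg\zeta|\le\theta R/2.\label{diff}
\end{align}

\section{Propagation along characteristic lines}\label{Prop}

We begin with the macroscopic states of zero energy. The following lemma adapts the argument of \cite[Thm.~3.1]{DP}. Here the surface carrying the data is unknown, and it turns out to be a plane.

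\begin{lemma}\label{LemModel}
Assume \eqref{H}. Let $A,M,\Gamma$ be defined by a Lipschitz function $f$, either in $\Omega$ as above or in all of $\R^3$. Let $\vc y$ be Lipschitz, with $\nabla\vc y\in SO(3)$ a.e.\ in $A$ and $\nabla\vc y\in\PP$ a.e.\ in $M$. Then:
\begin{itemize}
\item[(i)] $\nabla\vc y=\mt Q$ is constant in $A$, and $\partial_{\vc p}\vc y=\vc q$ is constant in $M$;
\item[(ii)] $\Gamma$ is planar, and its upward unit normal $\vc m$ is parallel to $\mt Q^T\vc q-\vc w$ and satisfies $\vc p\cdot\vc m\ne0$;
\item[(iii)] near $\Gamma$ the gradient of $\vc y$ in $M$ equals
\begin{equation}\label{Fdef}
\mt F:=\mt Q+\frac{(\vc q-\mt Q\vc p)\otimes\vc m}{\vc p\cdot\vc m}\in\PP .
\end{equation}
If the domain is $\R^3$, this holds in all of $M$.
\end{itemize}
In particular $\vc m$ and $\mt F$ are determined by $\mt Q$ and $\vc q$.
\end{lemma}

\begin{proof}
Both $A$ and $M$ are connected, so (i) follows from (R1) and Lemma \ref{LemPS}. The function $\vc q\cdot\vc y-\vc w\cdot\vc x$ is constant in $M$. By continuity, $(\mt Q^T\vc q-\vc w)\cdot\vc x$ is constant on $\Gamma$. Since $|\vc q|=1\ne|\vc w|$, the surface $\Gamma$ is planar with the stated normal.

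If $\vc p$ were tangent to $\Gamma$, the derivative of $\vc y|_\Gamma$ in the direction $\vc p$ would equal both $\mt Q\vc p$ and $\vc q$. This is impossible because $|\vc p|\neq1$. Finally, $\vc y(\vc x+t\vc p)=\vc y(\vc x)+t\vc q$ on every segment that starts at $\vc x\in\Gamma$ and lies in $M$. This gives (iii).
\end{proof}

At small positive energy we need more than the convergence of $\vc y$ to an affine map. We need it to look affine on every scale larger than the expected twin width.

\begin{definition}\label{DefAff}
Let $h_j\to0$, and let $\vc y_j$ be uniformly Lipschitz in a neighbourhood of the closure of a ball $B$. The sequence is \emph{$\mt F$-affine in $B$ above the scale $h_j$} if
\begin{equation}\label{aff}
\frac1{\ell_j}\int_B|\vc y_j(\vc x+\ell_j\vcg\xi)-\vc y_j(\vc x)-\ell_j\mt F\vcg\xi|\dd\vc x\to0
\end{equation}
for every $\vcg\xi\in\R^3$ and every sequence $\ell_j\to0$ with $\ell_j/h_j\to\infty$.
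\end{definition}

The proof of the next proposition has three ingredients. We first discard the characteristic lines near which the energy concentrates. We then show that, where a remaining line crosses the phase boundary, the configuration resembles the same planar interface on all scales from $\ell_j$ to $1$. This allows us to apply \eqref{diff} on balls whose radius grows with the distance from the austenite, and to integrate along the line.

\begin{proposition}\label{PropTr}
Assume \eqref{H}. Let $f_j\in\mathcal G_L$ define the sets $A_j,M_j,\Gamma_j$, and let $\vc y_j\colon\Omega\to\R^3$ be $N$-Lipschitz. Suppose that $f_j\to f$ and $\vc y_j\to\vc y$ uniformly, and that for some $h_j\to0$
\begin{equation}\label{budget}
\int_{A_j}\dist^2(\nabla\vc y_j,SO(3))\dd\vc x=O(h_j),\qquad\int_{M_j}\dist^2(\nabla\vc y_j,K)\dd\vc x=O(h_j^2).
\end{equation}
Then Lemma \ref{LemModel} applies to $f$ and $\vc y$. With $\mt F$ as in \eqref{Fdef}, the sequence $\vc y_j$ is $\mt F$-affine above the scale $h_j$ in some ball $B\Subset M$.
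\end{proposition}

\begin{proof}
By (R1) and \eqref{Ppc}, the limit satisfies the hypotheses of Lemma \ref{LemModel}. Let $\mt Q,\vc q,\vc m,\mt F$ be as in that lemma. Define $\vc y_*(\vc x):=\mt Q\vc x$ for $\vc x\cdot\vc m\le0$, and $\vc y_*(\vc x):=\mt F\vc x$ otherwise. Fix $\vc x_0\in\Gamma$ and $R_0\in(0,1)$ such that $B(\vc x_0,2R_0)\subset\Omega$ and $\vc y=\vc y(\vc x_0)+\vc y_*(\cdot-\vc x_0)$ in this ball. Let $\vcg\tau=\pm\vc p/|\vc p|$, with the sign chosen so that $c_0:=\vcg\tau\cdot\vc m>0$. We take
\[
B:=B\bigl(\vc x_0+\tfrac18R_0\vcg\tau,\ \tfrac1{32}c_0R_0\bigr).
\]
Fix $\ell_j$ and $\vcg\xi$ as in Definition \ref{DefAff}. After multiplying $\ell_j$ by a constant, we may assume $|\vcg\xi|\le\theta c_0/8$. In this proof constants may depend on the sequence, but not on $j$.

\paragraph{Good lines.} Let $\mu_j$ be the measure on $\Omega$ whose density is the integrand in \eqref{budget}. Since $\mu_j(\Omega)=o(\ell_j)$, there are positive numbers $\sigma_j\to0$ with $\mu_j(\Omega)/(\sigma_j\ell_j)\to0$. We call a line $l$ parallel to $\vcg\tau$ \emph{good} if
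\begin{equation}\label{good}
\mu_j(\{\vc x:\dist(\vc x,l)<r\})\le\sigma_j\ell_jr^2\qquad\text{for all }r>0 .
\end{equation}
Apply the weak type inequality for the maximal function to the projection of $\mu_j$ on $\vcg\tau^\perp$. It shows that the other lines meet $\vcg\tau^\perp$ in a set of area at most $C\mu_j(\Omega)/(\sigma_j\ell_j)$, which tends to zero. A \emph{good point} is a point of $\Gamma_j\cap B(\vc x_0,R_0/2)$ that lies on a good line.

\paragraph{The interface near a good point.} Let $\vc z_j$ be good points and let $r_j\in[\ell_j,R_0/4]$. We claim that
\begin{equation}\label{claim}
r_j^{-1}\bigl(\vc y_j(\vc z_j+r_j\,\cdot)-\vc y_j(\vc z_j)\bigr)\to\vc y_*\qquad\text{uniformly in }B_2,
\end{equation}
and that the graphs $r_j^{-1}(\Gamma_j-\vc z_j)$ converge to $\vc m^\perp$ uniformly over the disc of radius $2$. Since $\vc z_j$ and $r_j$ are arbitrary, the convergence is then uniform over all good points and all $r\in[\ell_j,R_0/4]$.

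It suffices to prove the claim along a subsequence of any given subsequence. If $r_j$ stays away from zero, it follows from $\vc y_j\to\vc y$ and $f_j\to f$. Suppose that $r_j\to0$. Along a subsequence, the rescaled maps and graphs converge locally uniformly on the whole space. By \eqref{good}, $r_j^{-3}\mu_j(B(\vc z_j,kr_j))\le\sigma_jk^2\to0$ for every $k$. The limit is therefore a planar interface as in Lemma \ref{LemModel}, with some data $\mt Q',\vc q'$. It remains to show that $\mt Q'=\mt Q$ and $\vc q'=\vc q$.

Let $\gamma:=1/(2+2L)$. For a good point $\vc z$ and $r\in[\ell_j,R_0/4]$, the ball $B(\vc z+r\vc e_3,\gamma r)$ lies in $M_j$, and $B(\vc z-r\vc e_3,\gamma r)$ lies in $A_j$. We have just seen that every limit of rescaled maps is affine on the martensite side, with gradient in $\PP_N$. Hence, for $j$ large and all such $\vc z,r$, the map $\vc y_j$ is almost affine in $B(\vc z+r\vc e_3,\gamma r)$. By \eqref{good}, the mean energy on each of the two balls is at most $C\sigma_j\ell_j/r$.

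Let $\vc q_j(\vc z,r)$ be the mean of $\partial_{\vc p}\vc y_j$ over $B(\vc z+r\vc e_3,\theta\gamma r)$. If $r\le r'\le(1+\theta\gamma/2)r$, the balls corresponding to $r$ and $r'$ share a fixed fraction of their volume. So \eqref{osc} gives $|\vc q_j(\vc z,r)-\vc q_j(\vc z,r')|\le C(\sigma_j\ell_j/r)^{1/4}$. Summing a geometric series, we find
\[
|\vc q_j(\vc z_j,r_j)-\vc q_j(\vc z_j,R_0/4)|\le C\sigma_j^{1/4}.
\]
By weak convergence of the gradients, the two means tend to $\vc q'$ and to $\vc q$. Thus $\vc q'=\vc q$. The same argument on the balls $B(\vc z-r\vc e_3,\gamma r)$, with the means of $\nabla\vc y_j$ and with (R1) in place of \eqref{osc}, gives $\mt Q'=\mt Q$. The claim is proved.

\paragraph{Summation over the martensite.} Let $\vc z$ be a good point and $t\in[\ell_j,R_0/4]$. By the claim, for $j$ large the ball $B(\vc z+t\vcg\tau,c_0t/2)$ lies in $M_j$. On this ball $\vc y_j$ differs by $o(1)\,t$ from an affine map of gradient $\mt F$. Here $o(1)\to0$ uniformly in $\vc z$ and $t$.

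For each $r=2^k\ell_j\le R_0/4$, $k\ge0$, put $R=c_0r/4$. Among the points $\vc z+t\vcg\tau$ with $\vc z$ good and $r\le t\le\min\{2r,R_0/4\}$, choose a maximal $\theta R/2$-separated set. These points lie within $2r$ of the Lipschitz graph $\Gamma_j$, so there are at most $Cr^{-2}$ of them. Collecting all values of $r$, we obtain balls $B(\vc x_i,R_i)\subset M_j$ in which $\vc y_j$ is almost affine.

On a ball of generation $r$ the distance from $\Gamma_j$ is between $c_0r/4$ and $3r$. The balls therefore have bounded overlap. By \eqref{good}, their mean energies satisfy $\bar E_i\le C\sigma_j\ell_j/R_i$. By construction, $V_j:=\bigcup_iB(\vc x_i,\theta R_i/2)$ contains $\vc z+t\vcg\tau$ for all good $\vc z$ and all $t\in[\ell_j,R_0/4]$.

Let $\vc v_j:=\partial_{\vc p}\vc y_j$. Since $\ell_j|\vcg\xi|\le\theta R_i/2$, we may use \eqref{diff} on each ball. With the Cauchy--Schwarz inequality this gives
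\begin{align}
\int_{V_j}|\vc v_j(\cdot+\ell_j\vcg\xi)-\vc v_j|
&\le C\sum_iR_i^{3/2}\mu_j(B(\vc x_i,R_i))^{1/2}+C\ell_j\sum_{k\ge0}(2^{-k}\sigma_j)^{1/4}\notag\\
&\le C\mu_j(M_j)^{1/2}+C\ell_j\sigma_j^{1/4}=o(\ell_j).\label{sum}
\end{align}
The last step uses $\mu_j(M_j)=O(h_j^2)$.

\paragraph{Integration along the lines.} Put $\vc d_j(\vc x):=\vc y_j(\vc x+\ell_j\vcg\xi)-\vc y_j(\vc x)-\ell_j\mt F\vcg\xi$. For $j$ large and $\vc x\in B$, we have $\vc x-\frac1{16}R_0\vcg\tau\in M_j$ and $\vc x-\frac14R_0\vcg\tau\in A_j$. Hence $\vc x=\vc z+t\vcg\tau$ with $\vc z\in\Gamma_j\cap B(\vc x_0,R_0/2)$ and $t\in[R_0/16,R_0/4]$.

If the line $l$ through $\vc x$ is good, \eqref{claim} with $r_j=\ell_j$ gives $\vc d_j(\vc z+\ell_j\vcg\tau)=o(\ell_j)$, uniformly in $\vc z$. So, for almost every good line,
\[
|\vc d_j(\vc x)|\le o(\ell_j)+\frac1{|\vc p|}\int_{l\cap V_j}|\vc v_j(\cdot+\ell_j\vcg\xi)-\vc v_j|\dd\mathcal H^1 .
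\]
The points of $B$ on the other lines form a set of measure $o(1)$, on which $|\vc d_j|\le C\ell_j$. Fubini's theorem and \eqref{sum} now give \eqref{aff}.
\end{proof}

\section{Surface energy and simple laminates}\label{Lam}

We next combine Definition \ref{DefAff} with a bound on the area of the twin boundaries. On the scale $h_j$ one then sees a stress-free deformation of the whole space, with locally finite surface energy and average gradient $\mt F$. Such deformations are described by (R3).

\begin{proposition}\label{PropLam}
Let $B\Subset B'$ be balls. Let $\vc y_j\colon B'\to\R^3$ be uniformly Lipschitz and $\mt F$-affine in $B$ above the scale $h_j$. Let $\chi_j\in BV(B';\{1,2\})$, and set
\[
E_j:=\int_{B'}\dist^2(\nabla\vc y_j,SO(3)\mt U_{\chi_j})\dd\vc x,\qquad S_j:=h_j|D\chi_j|(B').
\]
Assume that $E_j\to0$. If $S_j$ is bounded, then $\mt F$ is a simple laminate. If $S_j\to0$, then $\mt F\in K$.
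\end{proposition}

\begin{proof}
For $\vc x\in B$ put $\vc y_{j,\vc x}:=h_j^{-1}(\vc y_j(\vc x+h_j\,\cdot)-\vc y_j(\vc x))$ and $\chi_{j,\vc x}:=\chi_j(\vc x+h_j\,\cdot)$. For a map $\vc u$ and $\Lambda>0$ write
\[
D(\vc u,\Lambda):=\int_{B_1}|\Lambda^{-1}\vc u(\Lambda\vcg\xi)-\mt F\vcg\xi|\dd\vcg\xi .
\]
We have
\[
\lim_{\Lambda\to\infty}\ \limsup_{j\to\infty}\int_BD(\vc y_{j,\vc x},\Lambda)\dd\vc x=0 .
\]
Otherwise the integral would stay away from zero along some $\Lambda_k\to\infty$ and $j_k\to\infty$ with $\Lambda_kh_{j_k}\to0$. By dominated convergence in $\vcg\xi$, this contradicts \eqref{aff} for a sequence with $\ell_{j_k}=\Lambda_kh_{j_k}$.

Choose $\Lambda_k\to\infty$ such that the upper limit above is less than $4^{-k}$. If $k_j\to\infty$ slowly enough, then for all $k\le k_j$ the three functions
\[
\vc x\mapsto D(\vc y_{j,\vc x},\Lambda_k),\qquad \vc x\mapsto\int_{B_k}\dist^2(\nabla\vc y_{j,\vc x},SO(3)\mt U_{\chi_{j,\vc x}}),\qquad \vc x\mapsto|D\chi_{j,\vc x}|(B_k)
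\]
are defined on $B$. Their integrals are at most $4^{-k}$, $Ck^3E_j$ and $Ck^3S_j$, the last two by Fubini's theorem. By Chebyshev's inequality there is a point $\vc x_j\in B$ at which, for all $k\le k_j$, they are at most $C2^k$ times these bounds.

Along a subsequence, $\vc y_{j,\vc x_j}\to\vc u$ locally uniformly and $\chi_{j,\vc x_j}\to\chi$ in $L^1_{loc}(\R^3)$. Here $\vc u$ is Lipschitz, $\chi\in BV_{loc}(\R^3;\{1,2\})$, and
\begin{equation}\label{blowdown}
D(\vc u,\Lambda_k)\le C2^{-k}\qquad\text{for all }k .
\end{equation}
Apply (R1) on an arbitrary ball $\omega$ and pass to the limit. The squared distance from $SO(3)\mt U_i$ of the mean of $\nabla\vc u$ over $\omega$ is then at most $C|\omega\cap\{\chi\ne i\}|/|\omega|$. At Lebesgue points this yields $\nabla\vc u\in SO(3)\mt U_\chi$ a.e.

If $\chi$ is constant, then $\vc u$ is affine by (R1), and \eqref{blowdown} gives $\mt F\in K$. This is the case when $S_j\to0$. Note that every matrix in $K$ is a simple laminate.

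If $\chi$ is not constant, we apply (R3) in every ball. The jump set of $\chi$ is then a locally finite union of disjoint, hence parallel, planes. Let $\vcg\nu$ be their normal. Between consecutive planes $\nabla\vc u$ is constant, and by the jump condition all its values agree on $\vcg\nu^\perp$. A well contains at most one matrix with a given restriction to $\vcg\nu^\perp$. So $\nabla\vc u$ takes two values $\mt G_i\in SO(3)\mt U_i$, with $\mt G_2-\mt G_1=\vc c\otimes\vcg\nu$. By \eqref{blowdown}, $\mt F$ is a weak limit of fields with values in $\{\mt G_1,\mt G_2\}$. Thus $\mt F\in[\mt G_1,\mt G_2]$.
\end{proof}

\section{The scaling law}\label{Main}

We can now determine the order of the minimal energy. Recall that $\Phi$ is defined in \eqref{law} and $I_{\eps,\beta}$ in \eqref{energy}.

\begin{theorem}\label{ThmLaw}
Assume \eqref{H} and let $L\ge0$. There is $c>0$ such that, for all $\eps\in(0,1]$, all $\beta>0$ and all configurations,
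\[
I_{\eps,\beta}(f,\vc y,\chi)\ge c\,\Phi(\eps,\beta).
\]
If the graph of some $f\in\mathcal G_L$ lies in a classical habit plane, there is also $C>0$ such that $\inf I_{\eps,\beta}\le C\,\Phi(\eps,\beta)$ for all these $\eps$ and $\beta$.
\end{theorem}

The hypothesis of the upper bound holds with $f=0$ if the specimen is cut parallel to a classical habit plane. The next theorem shows that it is also necessary. In particular, for fixed $\beta$, the minimal energy of any given nonclassical interface, divided by $\eps^{2/3}$, tends to infinity as $\eps\to0$.

\begin{theorem}\label{ThmSel}
Assume \eqref{H}. Let $\eps_j\to0$ and $\eps_j/\beta_j\to0$, and let $(f_j,\vc y_j,\chi_j)$ be configurations with $I_{\eps_j,\beta_j}(f_j,\vc y_j,\chi_j)=O(\Phi(\eps_j,\beta_j))$. Then a subsequence of $f_j$ converges uniformly to a function whose graph $\Gamma$ lies in a classical habit plane. Along it, $\nabla\vc y_j$ converges weakly in $L^2$ to a rotation $\mt Q$ below $\Gamma$, and to $\mt Q(\mt 1+\vc b\otimes\vc m)$ in an upper neighbourhood of $\Gamma$, with $\vc b,\vc m$ as in \eqref{CTM}.
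\end{theorem}

\subsection{Proof of Theorems \ref{ThmLaw} and \ref{ThmSel}}

\paragraph{The length scale.} The energy is nondecreasing in $\eps$ and in $\beta$. Also, $\Phi(\eps,\beta)=\Phi(\eps,1)$ for $\beta\ge1$, and $\Phi(\eps,\beta)=\Phi(\beta,\beta)$ for $\beta\le\eps\le1$. For the lower bound and for Theorem \ref{ThmSel} we may thus assume $\eps\le\beta\le1$. Set
\[
h(\eps,\beta):=\max\{\eps^{1/3},(\eps/\beta)^{1/2}\}\le1 .
\]
Then $\Phi=\eps/h$, $\Phi\le h^2$ and $\Phi\le\beta h$. So $I_{\eps,\beta}\le\alpha\Phi$ implies
\begin{equation}\label{three}
E_A\le\alpha h,\qquad E_M\le\alpha h^2,\qquad|D\chi|(M)\le\alpha/h .
\end{equation}

\paragraph{Lower bound.} Suppose that it fails. Then there are parameters and configurations with $I_{\eps_j,\beta_j}\le\alpha_j\Phi(\eps_j,\beta_j)$, where $0<\alpha_j\le1$ and $\alpha_j\to0$. Put $h_j:=\alpha_j^{1/2}h(\eps_j,\beta_j)$, so that $h_j\to0$. By \eqref{three},
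\[
E_A\le h_j,\qquad E_M\le h_j^2,\qquad h_j|D\chi_j|(M_j)\le\alpha_j^{3/2}\to0 .
\]
Lemma \ref{LemTrunc} lets us replace $\vc y_j$ by $N$-Lipschitz maps with $E_A=O(h_j)$ and $E_M=O(h_j^2)$. After adding constants and taking a subsequence, $f_j$ and $\vc y_j$ converge uniformly. By Proposition \ref{PropTr}, the sequence is $\mt F$-affine above the scale $h_j$ in a ball $B\Subset M$, with $\mt F$ of the form \eqref{Fdef}. Proposition \ref{PropLam}, applied with $B\Subset B'\Subset M$, gives $\mt F\in K$. This contradicts \eqref{H}.

\paragraph{Selection of the habit plane.} In the setting of Theorem \ref{ThmSel}, put $h_j:=h(\eps_j,\beta_j)$, which tends to zero. Now \eqref{three} holds with bounded $\alpha$. We truncate and pass to a subsequence as before. The truncation changes the gradients by $o(1)$ in $L^2$, so it does not affect their weak limit.

By Proposition \ref{PropTr}, the limit interface is planar, with gradients $\mt Q$ and $\mt F=\mt Q(\mt 1+\vc b\otimes\vc m)$ on its two sides. By Proposition \ref{PropLam}, $\mt F$ is a simple laminate, and hence so is $\mt 1+\vc b\otimes\vc m$. By \eqref{H} this matrix is not in $K$, so \eqref{CTM} holds with $\lambda\in(0,1)$. This proves Theorem \ref{ThmSel}.

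\paragraph{Upper bound.} The constructions are those of Kohn and M\"uller \cite{KM92,KM94}; see \cite{CC,SPDBJ} for nonlinear versions. The configuration $\vc y=\mt U_1\vc x$, $\chi=1$ has energy at most $C\beta$.

For the other two terms of $\Phi$, take a solution of \eqref{CTM} with $\vc m$ normal to $\Gamma$ and pointing into $M$. By \eqref{H}, $\vcg\nu$ is not parallel to $\vc m$. Let $s:=\vc x\cdot\vcg\nu$, let $t$ be the signed distance from the plane of $\Gamma$, and set
\[
\vc y(\vc x):=\vc x+\max\{t,0\}\,\vc b+u(s,t)\,\vc c .
\]
In $A$ the elastic energy density is at most $C|\nabla u|^2$. In $M$ we have
\[
\nabla\vc y=\mt G_1+(\lambda+\partial_su)\,\vc c\otimes\vcg\nu+\partial_tu\,\vc c\otimes\vc m .
\]
We take $\chi=1$ where $\partial_su=-\lambda$ and $\chi=2$ where $\partial_su=1-\lambda$. At such points the density is at most $C|\partial_tu|^2$.

For $\vartheta\in[0,1]$ let $a_\vartheta:=(1-\vartheta+\vartheta\lambda)/2$. Let $u_\vartheta$ be the $1$-periodic Lipschitz function with $u_\vartheta(0)=0$ whose slope is $1-\lambda$ on $[0,\lambda/2]\cup[a_\vartheta,a_\vartheta+\lambda/2]$ and $-\lambda$ on the rest of $[0,1]$. Then $u_0(s)=\frac12u_1(2s)$ and $|\partial_\vartheta u_\vartheta|\le1$.

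Straight twins are needed only when $\eps\le\beta$. Put $h=(\eps/\beta)^{1/2}$. Take $u=hu_1(s/h)$ for $t\ge0$, and multiply this by $\max\{1+t/h,0\}$ for $t<0$. The energy is at most $C(\beta h+\eps/h)\le C(\beta\eps)^{1/2}$.

For branched twins put $h=\eps^{1/3}$, $h_k=2^{-k}h$ and $t_k=4\cdot3^{-k}$, noting that $t<t_0$ in $\Omega$. Let $k_*$ be the first index with $h_{k_*}\ge t_{k_*}$. For $k<k_*$ and $t_{k+1}\le t\le t_k$ define
\[
u(s,t):=h_k\,u_\vartheta(s/h_k),\qquad \vartheta=\frac{t-t_{k+1}}{t_k-t_{k+1}} .
\]
For $0\le t\le t_{k_*}$ let $u(s,t):=(t/t_{k_*})\,u(s,t_{k_*})$ and keep $\chi$ independent of $t$. For $t\le0$ let $u=0$. The function $u$ is continuous.

The layer of index $k<k_*$ has elastic energy at most $Ch_k^2/t_k$, and its twin boundaries have area at most $Ct_k/h_k$. The same bounds hold for the last layer with $k=k_*$, because there $t_{k_*}\le h_{k_*}\le\frac32t_{k_*}$ and $\nabla u$ is bounded. The total energy is at most
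\[
C\sum_{k\ge0}\Bigl(h^2\bigl(\tfrac34\bigr)^k+\frac\eps h\bigl(\tfrac23\bigr)^k\Bigr)\le C\eps^{2/3}.
\]
This completes the proof of Theorem \ref{ThmLaw}.\qed

\subsection{Affine boundary conditions}

Ball and James \cite{BJ92} proved that the three-dimensional two well problem has no stress-free solution with boundary data $\mt F\vc x$, if $\mt F\in K^{qc}\setminus K$. Our arguments give a quantitative version of their theorem. It holds for every twin, without assumption \eqref{H}.

\begin{theorem}\label{ThmDir}
Let $\omega\subset\R^3$ be a bounded Lipschitz domain and let $\mt F\in K^{qc}\setminus K$. Let $J(\eps)$ be the infimum of
\[
\int_\omega\dist^2(\nabla\vc y,SO(3)\mt U_\chi)\dd\vc x+\eps|D\chi|(\omega)
\]
over $\chi\in BV(\omega;\{1,2\})$ and $\vc y\in\mt F\vc x+W^{1,2}_0(\omega;\R^3)$. Then there is $c>0$ such that $J(\eps)\ge c\,\eps^{2/3}$ for all $\eps\in(0,1]$. If $\mt F$ is not a simple laminate, then $\eps^{-2/3}J(\eps)\to\infty$ as $\eps\to0$.
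\end{theorem}

\begin{proof}
Consider competitors $\vc y_j$ with elastic energy $O(h_j^2)$, where $h_j\to0$, and extend them by $\mt F\vc x$. Fix a ball $B\Subset\omega$ and a translate $B^*$ of it in the direction $\vc p$, at positive distance from $\omega$. We truncate $\vc y_j$ by (R2) on a ball $B_R$. The resulting constant $N$, and hence $\theta$, does not depend on $R$. So we may take $R$ with $\omega\cup B^*\subset B_{\theta R/2}$.

After adding constants, a subsequence converges uniformly to a map which equals $\mt F\vc x$ outside $\omega$ and has gradient in $\PP$. By Lemma \ref{LemPS} this map is $\mt F\vc x$. Thus $\vc y_j$ is almost affine in $B_R$ for $j$ large. For $\ell_j,\vcg\xi$ as in Definition \ref{DefAff}, estimate \eqref{diff} gives
\[
\int_{B_{\theta R/2}}|\partial_{\vc p}\vc y_j(\cdot+\ell_j\vcg\xi)-\partial_{\vc p}\vc y_j|\le Ch_j+C\ell_jh_j^{1/2}=o(\ell_j).
\]
Since $\nabla\vc y_j\to\mt F$ in $L^2(B_R\setminus\omega)$, \eqref{aff} holds in $B^*$. Integrating in the direction $\vc p$, we obtain it in $B$.

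Suppose that the total energies are at most $\alpha_j\eps_j^{2/3}$, with $\alpha_j\to0$. Taking $h_j=\alpha_j^{1/2}\eps_j^{1/3}$ in Proposition \ref{PropLam} gives $\mt F\in K$, a contradiction. If the total energies are $O(\eps_j^{2/3})$ with $\eps_j\to0$, we take $h_j=\eps_j^{1/3}$ and find that $\mt F$ is a simple laminate.
\end{proof}

\subsection{The cubic to tetragonal transformation}

Let $\mt U_1=\diag(\eta_2,\eta_1,\eta_1)$ and $\mt U_2=\diag(\eta_1,\eta_2,\eta_1)$ in the cubic basis, with $\eta_1\ne\eta_2$. Then $\vc p$ and $\vc w$ lie along the third cubic axis, with $|\vc p|=1/\eta_1$ and $|\vc w|=\eta_1$. The middle eigenvalue of both matrices is $\eta_1$. Assumption \eqref{H} is therefore equivalent to $\eta_1\ne1$. It cannot be dropped, since for $\eta_1=1$ a single variant meets austenite without stress.

By \cite{BJ87}, classical habit planes exist when $\eta_1<1<\eta_2$ and $\eta_1^{-2}+\eta_2^{-2}<2$, and also when $\eta_2<1<\eta_1$ and $\eta_1^2+\eta_2^2<2$. The first case includes indium--thallium. For these lattice parameters and a specimen cut along a habit plane, Theorem \ref{ThmLaw} gives $c\,\Phi\le\inf I_{\eps,\beta}\le C\,\Phi$. The crossover between the energy of straight twins and that of branched twins occurs at $\beta\sim\eps^{1/3}$, as in the scalar model. No smallness of the transformation strain is required.

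\section{Concluding remarks}\label{Concl}

We have obtained the Kohn--M\"uller law, and the selection of the classical habit planes, from a three-dimensional frame-indifferent energy. The lower bounds extend at once to energy densities that dominate a multiple of the squared distance from the wells. The results have three restrictions.

First, the phase boundary must be a graph with a fixed Lipschitz constant, although this constant is arbitrary. The geometrically linear results of \cite{CO09,CO12} need no such assumption. Our proof uses balls filled with martensite alone, and we do not know whether fine mixtures of austenite and martensite can lower the order of the energy.

Second, the martensite consists of two variants, as in \eqref{CTM} and \cite{KM94}. With three tetragonal variants the plane strain theorem is not available, and there are exact stress-free solutions for a relatively open set of affine boundary data \cite{CDK}. The present argument therefore cannot extend to that case.

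Third, our constants come from compactness arguments, so we do not know how they behave as \eqref{H} degenerates. When $|\vc p|=1$ the interface may be tangent to the characteristic lines. A similar two-dimensional degeneracy is the exceptional case in \cite[Sec.~3]{DP}. It would be interesting to find the energy of such interfaces, and the rate of divergence of $\eps^{-2/3}J(\eps)$ in Theorem \ref{ThmDir}.

\end{document}
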